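\documentclass{elsart}
\usepackage{amsfonts,amsmath,amssymb}
\begin{document}

\begin{frontmatter}
\title{The average kissing number in eight and twenty-four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A curvature is assigned to each ball in a packing of balls of arbitrary radii. It is the deficit in the number of neighbors, corrected by a nonlinear graph Laplacian of the logarithm of the radii. This curvature is shown to be nonnegative in dimensions $8$ and $24$. It follows that the average kissing number of Kuperberg and Schramm is exactly $240$ in dimension $8$ and exactly $196560$ in dimension $24$. The upper bounds in dimensions $5$, $6$, $7$ and $9$ are also improved.
\end{abstract}

\begin{keyword}
sphere packing, average kissing number, combinatorial curvature, Laplacian, positive definite kernel
\end{keyword}
\end{frontmatter}

\section{Introduction}

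In \cite{KS}, Kuperberg and Schramm asked how large the average number of neighbors can be in a finite packing of balls whose radii are allowed to differ. The supremum $\kappa_n$ over all such packings in $\mathbb{R}^n$ is called the average kissing number. Euler's formula gives $\kappa_2=6$. In general $\kappa_n\le 2\tau_n$, where $\tau_n$ is the kissing number for congruent balls, as one sees by charging each tangency to the smaller ball. Kuperberg and Schramm proved that $12.566<\kappa_3<14.93$, so that $\kappa_n$ can exceed $\tau_n$. Eppstein, Kuperberg and Ziegler \cite{EKZ} raised the lower bound to $12.612$, and Glazyrin \cite{Gla} improved the upper bounds for $n=3,4,5$. Dostert, Kolpakov and de Oliveira Filho \cite{DKO} then used semidefinite programming to improve the upper bounds for $3\le n\le 9$. To our knowledge, $\kappa_n$ has not been determined for any $n\geq3$, and the best bounds in dimensions $8$ and $24$ have been
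\[
240\le\kappa_8\le408.386,\qquad 196560\le\kappa_{24}\le393120 .
\]
We shall prove that $\kappa_8=240$ and $\kappa_{24}=196560$ (Theorem \ref{main}).

Our point of view resembles that of Glickenstein's work on the combinatorial Yamabe flow \cite{Gli}, which builds on Cooper and Rivin \cite{CR}. There the radii of a sphere packing play the role of a conformal factor, and curvature measures the angular room left unused at a vertex. The key observation is that a variation of $\log r$ changes the curvature by a discrete Laplacian, which obeys a divergence theorem. Our definition has a similar form. The curvature of a ball will be its deficit of neighbors minus a Laplacian of $\log r$. A large ball may have very many neighbors, but the Laplacian pays for them, and it disappears when we sum over the packing. The problem then becomes one of showing that packings have nonnegative curvature. The flow itself is not needed.

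Weighting a tangency by the ratio of the two radii goes back to \cite{KS}. To bound the sum of the weights we use positive definite functions on the sphere, in the manner of Delsarte, Goethals and Seidel \cite{DGS}. Kernels which also depend on the radii were introduced by de Laat, de Oliveira Filho and Vallentin \cite{LOV} and applied to $\kappa_n$ in \cite{DKO}, the work closest to ours. What is new here is the choice of weights and an explicit construction of sharp kernels. We deform the polynomials with which Levenshtein \cite{Lev} and Odlyzko and Sloane \cite{OS} found $\tau_8$ and $\tau_{24}$, and then divide each deformed polynomial by its own mean. The proof of the main theorem uses only rational arithmetic, and its data are displayed in full.

\section{Sphere packings and curvature}

A packing is a collection of closed balls in $\mathbb{R}^n$ with disjoint interiors. Let $r_i$ be the radius of ball $i$. We write $i\sim j$ if balls $i$ and $j$ are tangent, and $d_i$ for the number of neighbors of $i$. Thus $\kappa_n$ is the supremum, over finite packings, of the average of the $d_i$. For $i\sim j$ put
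\[
\delta_{ij}=\frac{r_j-r_i}{r_j+r_i}=\tanh\frac{\log r_j-\log r_i}{2},\qquad
x_{ij}=1+\delta_{ij}=\frac{2r_j}{r_i+r_j}.
\]
Note that $\delta_{ji}=-\delta_{ij}$.

Let $j$ and $k$ be distinct neighbors of $i$, and let $\gamma_{ijk}$ be the angle which their centers subtend at the center of $i$. These two centers are at distance at least $r_j+r_k$. The law of cosines gives
\[
(r_j-r_k)^2+2(r_i+r_j)(r_i+r_k)(1-\cos\gamma_{ijk})\ge(r_j+r_k)^2,
\]
that is,
\begin{equation}\label{angle}
\cos\gamma_{ijk}\le1-\tfrac12\,x_{ij}x_{ik}.
\end{equation}
The case of equality is the face angle formula of \cite{Gli}. It will be important that the right side depends only on the product $x_{ij}x_{ik}$.

Now let $n=8$ or $n=24$, and let $\tau=240$ or $\tau=196560$ respectively. Let $\varepsilon_8$ be the smallest positive solution of $7\varepsilon-7\varepsilon^3=1$, so that $\varepsilon_8<3/20$, and let $\varepsilon_{24}=1/23$. Define an odd continuous function $\varphi$ by
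\[
\varphi(\delta)=\begin{cases}7\delta-7\delta^3,& n=8,\\ 23\delta,& n=24,\end{cases}
\qquad\text{if }|\delta|\le\varepsilon_n,
\]
and by $\varphi(\delta)=\operatorname{sign}\delta$ if $|\delta|\ge\varepsilon_n$. Our Laplacian is the nonlinear operator
\[
(\Delta f)_i=\sum_{j\sim i}\varphi\Bigl(\tanh\frac{f_j-f_i}{2}\Bigr).
\]

\begin{defn}
The \emph{curvature} of a ball $i$ with finitely many neighbors is
\[
K_i=\tau-d_i-(\Delta\log r)_i=\tau-\sum_{j\sim i}\bigl(1+\varphi(\delta_{ij})\bigr).
\]
\end{defn}

A neighbor of the same size as $i$ thus uses one of the $\tau$ available units of room, a much larger neighbor uses two, and a much smaller one uses none. Since $\varphi$ is odd, the two terms belonging to a tangency cancel in $\sum_i(\Delta f)_i$. Hence the total curvature of a finite packing depends only on its tangency graph:
\begin{equation}\label{total}
\sum_iK_i=\sum_i(\tau-d_i).
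\end{equation}

\section{Positive definite kernels}

In this section $n\ge3$ is arbitrary. We shall derive an inequality for the neighbors of a single ball from (\ref{angle}).

Let $u\in[-1,1]$ stand for the inner product of two unit vectors. To keep the numbers small we use a variable $s=\lambda u$ with $\lambda>0$. Let $P_k$ be the Gegenbauer polynomial $C_k^{(n/2-1)}(u)$, normalized to be monic in $s$. The standard expansion of the powers is
\begin{equation}\label{powers}
s^\ell=\sum_{0\le j\le\ell/2}\Bigl(\frac\lambda2\Bigr)^{2j}
\frac{\ell!}{j!\,(\ell-2j)!\,(\ell-2j+n/2)_j}\,P_{\ell-2j},
\end{equation}
where $(a)_j=a(a+1)\cdots(a+j-1)$. The coefficient of $P_0=1$ in a polynomial is called its \emph{mean}. A polynomial $G$ is called \emph{positive definite} if all of its coefficients in the basis $P_k$ are nonnegative. In that case, by the addition formula for spherical harmonics (see Schoenberg \cite{Sch}),
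\begin{equation}\label{schoenberg}
\sum_{j,k}w_jw_k\,G(\langle e_j,e_k\rangle)\ge0
\end{equation}
for any unit vectors $e_j\in\mathbb{R}^n$ and any real numbers $w_j$.

We need a second variable $z$, which will stand for the product in (\ref{angle}). Fix $c\in(0,1)$, put $Y=(z-c)/(1-c)$, and consider
\[
F(u,z)=F_0(u)+F_1(u)Y+F_2(u)Y^2+F_3(u)Y^3,
\]
where the $F_a$ are polynomials. Let $m_a$ be the mean of $F_a$, and let
\[
M(z)=m_0+m_1Y+m_2Y^2+m_3Y^3 .
\]

\begin{defn}\label{admissible}
We call $F$ \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(i)] For $z>c$ we have $F(1,z)>0$, and $F(u,z)\le0$ when $-1\le u\le1-z/2$.
\item[(ii)] $m_0\le0$, $m_1\le0$, $m_3>0$ and $0\le m_2/m_3\le c/(1-c)$.
\item[(iii)] The polynomials $F_3$ and $R_a=F_a-(m_a/m_3)F_3$, for $a=0,1,2$, are positive definite.
\end{enumerate}
The \emph{weight} of an admissible $F$ is the function
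\[
W(x)=\frac{M(x^2)}{F(1,x^2)},\qquad x>\sqrt c .
\]
\end{defn}

Note that $1/W(x)$ has the form of the usual linear programming bound for congruent neighbors, all with the same parameter $x$. The next proposition says that nothing is lost when the sizes are mixed.

\begin{prop}\label{local}
Let $F$ be admissible. Let $e_1,\dots,e_N$ be unit vectors in $\mathbb{R}^n$, and let $x_1,\dots,x_N>\sqrt c$ be numbers with $W(x_j)>0$. If $\langle e_j,e_k\rangle\le1-x_jx_k/2$ for all $j\ne k$, then
\[
\sum_{j=1}^NW(x_j)\le1 .
\]
\end{prop}

\begin{pf}
Let $z_*=\min_jx_j^2$. Then $z_*>c$ and $M(z_*)>0$, and every product $x_jx_k$ lies in $[z_*,\infty)$. Let $\mathcal{P}$ be the class of functions on $[z_*,\infty)$ given by a convergent series $\sum_{\ell\ge0}\alpha_\ell z^{-\ell}$ with all $\alpha_\ell\ge0$. This class is closed under products and under convergent sums with nonnegative coefficients, and its members are nonincreasing. It contains $1/(z-b)$ whenever $0\le b\le c$.

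By (ii), $m_3Y+m_2$ is a positive multiple of $z-b$, where $b=c-(1-c)m_2/m_3$ lies in $[0,c]$. Thus $1/Y$ and $1/(m_3Y+m_2)$ belong to $\mathcal{P}$. Write
\[
M=Y^2(m_3Y+m_2)(1-\theta),\qquad \theta=\frac{-m_0-m_1Y}{Y^2(m_3Y+m_2)} .
\]
Again by (ii), $\theta\in\mathcal{P}$. Since $M(z_*)>0$, we have $0\le\theta\le\theta(z_*)<1$ on $[z_*,\infty)$. Hence $M>0$ there, and
\[
\frac{Y^a}{M}=\frac{1}{Y^{2-a}(m_3Y+m_2)}\sum_{\ell\ge0}\theta^\ell\in\mathcal{P},\qquad a=0,1,2 .
\]
Now divide $F$ by its mean:
\begin{equation}\label{kernel}
\frac{F(u,z)}{M(z)}=1+\Bigl(\frac{F_3(u)}{m_3}-1\Bigr)+\sum_{a=0}^2R_a(u)\frac{Y^a}{M(z)} .
\end{equation}
By (iii), the right side is $1$ plus a convergent sum of terms $G(u)z^{-\ell}$ with $G$ positive definite. For each such term and any real $w_j$,
\[
\sum_{j,k}w_jw_k\,G(\langle e_j,e_k\rangle)(x_jx_k)^{-\ell}\ge0,
\]
by (\ref{schoenberg}) applied to the numbers $w_jx_j^{-\ell}$. We take $w_j=W(x_j)>0$ and find
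\[
\Bigl(\sum_jw_j\Bigr)^2\le\sum_{j,k}w_jw_k\frac{F(\langle e_j,e_k\rangle,x_jx_k)}{M(x_jx_k)}
\le\sum_j\frac{w_j^2}{W(x_j)}=\sum_jw_j .
\]
The second inequality holds because the terms with $j\ne k$ are nonpositive by (i). \qed
\end{pf}

\section{Dimension eight}

In this section $n=8$, $s=2u$ and $c=1/2$, so that $Y=2z-1$. Let
\begin{equation}\label{F8}
F=(2s-3+Y)\bigl(6s^3+9s^2-2+(9s^2+12s+2)Y\bigr)^2 .
\end{equation}
At $z=1$ this is $72(s-1)s^2(s+1)^2(s+2)^2$, which is a constant multiple of $1+u$ times the polynomial used for $\tau_8$ in \cite{Lev,OS}.

\begin{lem}\label{eight}
The polynomial (\ref{F8}) is admissible, and for $|\delta|\le3/20$ its weight satisfies
\[
240\,W(1+\delta)\ge1+7\delta-7\delta^3,
\]
with equality only at $\delta=0$.
\end{lem}

\begin{pf}
The first factor of $F$ is $4(u-1+z/2)$, and $F(1,z)=(1+Y)(82+62Y)^2$. This gives (i). Expanding (\ref{F8}), we get
\begin{align*}
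F_0&=72s^7+108s^6-162s^5-291s^4+108s^2+8s-12,\\
F_1&=252s^6+396s^5-357s^4-744s^3-132s^2+128s+28,\\
F_2&=270s^5+495s^4-48s^3-444s^2-184s-20,\\
F_3&=81s^4+216s^3+180s^2+48s+4 .
\end{align*}
Formula (\ref{powers}) reads
\begin{gather*}
s^2=P_2+\tfrac12,\qquad s^3=P_3+\tfrac65P_1,\qquad s^4=P_4+2P_2+\tfrac35,\\
s^5=P_5+\tfrac{20}7P_3+2P_1,\qquad s^6=P_6+\tfrac{15}4P_4+\tfrac{30}7P_2+1,\\
s^7=P_7+\tfrac{14}3P_5+\tfrac{15}2P_3+4P_1 .
\end{gather*}
The coefficients $f_{a,k}$ of $P_k$ in $F_a$ are therefore as follows.
\[
\begin{array}{c|rrrr}
k&f_{0,k}&f_{1,k}&f_{2,k}&f_{3,k}\\ \hline
0&-123/5&-1/5&55&713/5\\
1&-28&136/5&1492/5&1536/5\\
2&-78/7&234&546&342\\
3&540/7&2712/7&5064/7&216\\
4&114&588&495&81\\
5&174&396&270&0\\
6&108&252&0&0\\
7&72&0&0&0
\end{array}
\]
The row $k=0$ gives (ii), since $c/(1-c)=1$. It also gives
\[
\frac{m_0}{m_3}=-\frac{123}{713}<-\frac16,\qquad \frac{m_1}{m_3}<0,\qquad \frac{m_2}{m_3}=\frac{275}{713}<\frac12 .
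\]
In every row with $k\ge1$ we have
\[
f_{3,k}\ge0,\qquad f_{0,k}\ge-\tfrac16f_{3,k},\qquad f_{1,k}\ge0,\qquad f_{2,k}\ge\tfrac12f_{3,k}.
\]
The $R_a$ have mean zero by definition, so (iii) follows.

Put $x=1+\delta$ and $\xi=x^2-1=2\delta+\delta^2$. Substituting $Y=1+2\xi$ gives
\[
240\,W(x)=\frac{12\,(108+672\xi+1207\xi^2+713\xi^3)}{(1+\xi)(36+31\xi)^2}.
\]
Hence
\[
240\,W(1+\delta)-(1+7\delta-7\delta^3)=\frac{7\delta^2\,Q(\delta)}{2(1+\xi)(36+31\xi)^2},
\]
where
\begin{align*}
Q(\delta)={}&(88+256\delta)+\delta^2(2458+16170\delta)\\
&+\delta^4(31558+27528\delta)+\delta^6(11532+1922\delta).
\end{align*}
Each of the four linear factors in parentheses is positive for $|\delta|\le3/20$. \qed
\end{pf}

\section{Dimension twenty-four}

In this section $n=24$, $s=4u$ and $c=3/4$, so that $Y=4z-3$. Let
\begin{equation}\label{F24}
F=(2s-5+Y)(s+1+3Y)^2A,\qquad A=(s+2)^2(s+1)^2s^2(s-1)^2 .
\end{equation}
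At $z=1$ this is $2(s-2)(s+4)^2A$, which is a constant multiple of $1+u$ times the polynomial used for $\tau_{24}$ in \cite{Lev,OS}. Here only one of the double roots has to move with $z$.

\begin{lem}\label{twentyfour}
The polynomial (\ref{F24}) is admissible, and for $|\delta|\le1/20$ its weight satisfies
\[
196560\,W(1+\delta)\ge1+23\delta,
\]
with equality only at $\delta=0$.
\end{lem}

\begin{pf}
The first factor of $F$ is $8(u-1+z/2)$, and
\[
F(1,z)=129600\,(3+Y)(5+3Y)^2.
\]
This gives (i). We have $A=s^8+4s^7+2s^6-8s^5-7s^4+4s^3+4s^2$ and
\begin{align*}
F_0&=(2s^3-s^2-8s-5)A,& F_1&=(13s^2-16s-29)A,\\
F_2&=(24s-39)A,& F_3&=9A .
\end{align*}
Using (\ref{powers}) with $\lambda=4$, we find the following coefficients $f_{a,k}$ of $P_k$ in $F_a$.
\[
\begin{array}{c|rrrr}
k&f_{0,k}&f_{1,k}&f_{2,k}&f_{3,k}\\ \hline
0&-7320/91&-2520/91&13560/91&11640/91\\
1&-289440/1547&-1440/91&59040/91&36000/91\\
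2&-26820/119&43740/119&7380/7&4500/7\\
3&-460/17&9660/17&25140/17&660\\
4&3561/34&34179/34&19728/17&8784/17\\
5&88188/323&12780/17&16560/17&4824/17\\
6&35879/171&115913/171&1318/3&130\\
7&3234/19&5580/19&4860/19&36\\
8&71&167&57&9\\
9&712/21&36&24&0\\
10&7&13&0&0\\
11&2&0&0&0
\end{array}
\]
The row $k=0$ says that $(m_0,m_1,m_2,m_3)=\frac{120}{91}(-61,-21,113,97)$. This gives (ii), since $c/(1-c)=3$, and also
\[
\frac{m_0}{m_3}<-\frac12,\qquad\frac{m_1}{m_3}<-\frac15,\qquad\frac{m_2}{m_3}<\frac32 .
\]
In every row with $k\ge1$ we have
\[
f_{3,k}\ge0,\qquad f_{0,k}\ge-\tfrac12f_{3,k},\qquad f_{1,k}\ge-\tfrac15f_{3,k},\qquad f_{2,k}\ge\tfrac32f_{3,k},
\]
and (iii) follows.

With $x=1+\delta$ and $\xi=2\delta+\delta^2$ as before, we now substitute $Y=1+4\xi$ to get
\[
196560\,W(x)=\frac{2\,(2+31\xi+101\xi^2+97\xi^3)}{(1+\xi)(2+3\xi)^2}.
\]
Hence
\[
196560\,W(1+\delta)-(1+23\delta)=\frac{\delta^2\,Q(\delta)}{2(1+\xi)(2+3\xi)^2},
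\]
where now
\[
Q(\delta)=68-192\delta-2374\delta^2-3714\delta^3-2114\delta^4-414\delta^5 .
\]
For $|\delta|\le1/20$, the absolute values of the nonconstant terms add up to less than $17$. So $Q(\delta)>0$. \qed
\end{pf}

\section{The average kissing number}

We are now ready to determine the sign of the curvature.

\begin{prop}\label{nonnegative}
In a packing in $\mathbb{R}^8$ or $\mathbb{R}^{24}$, every ball $i$ with finitely many neighbors has $K_i\ge0$. If some neighbor of $i$ is larger than $i$, then $K_i>0$.
\end{prop}

\begin{pf}
Let $J$ be the set of neighbors $j$ with $\delta_{ij}>-\varepsilon_n$. The remaining neighbors have $1+\varphi(\delta_{ij})=0$ and do not contribute to $K_i$. For $j\in J$, let $e_j$ be the unit vector pointing from the center of $i$ to the center of $j$, and put
\[
x_j=1+\min\{\delta_{ij},\varepsilon_n\}.
\]
Since $0<x_j\le x_{ij}$, inequality (\ref{angle}) gives $\langle e_j,e_k\rangle\le1-x_jx_k/2$ for distinct $j,k\in J$. Also $x_j>1-\varepsilon_n>\sqrt c$ in both dimensions. By Lemma \ref{eight} or Lemma \ref{twentyfour},
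\begin{equation}\label{compare}
\tau W(x_j)\ge1+\varphi(x_j-1)=1+\varphi(\delta_{ij})>0 .
\end{equation}
Thus Proposition \ref{local} applies, and
\[
\tau-K_i=\sum_{j\in J}\bigl(1+\varphi(\delta_{ij})\bigr)\le\tau\sum_{j\in J}W(x_j)\le\tau .
\]
If $r_j>r_i$ for some neighbor $j$, then $j\in J$ and $x_j>1$, so the first inequality in (\ref{compare}) is strict for that $j$. \qed
\end{pf}

\begin{thm}\label{main}
The average kissing numbers in dimensions $8$ and $24$ are
\[
\kappa_8=240,\qquad\kappa_{24}=196560 .
\]
\end{thm}

\begin{pf}
By (\ref{total}) and Proposition \ref{nonnegative}, every finite packing satisfies $\sum_i(\tau-d_i)\ge0$. Hence $\kappa_n\le\tau$.

In the $E_8$ lattice packing and in the Leech lattice packing, every ball has exactly $\tau$ neighbors \cite[Chapter 4]{CS}. Keep only the balls whose centers lie within distance $R$ of the origin. The proportion of these which lose a neighbor is $O(1/R)$, so the average number of neighbors tends to $\tau$ as $R\to\infty$. \qed
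\end{pf}

The case of equality is most naturally discussed for periodic packings. By this we mean packings which are invariant under a lattice of translations of full rank and have finitely many orbits of balls. Averages are then taken over the orbits.

\begin{cor}
In a periodic packing in $\mathbb{R}^8$ or $\mathbb{R}^{24}$, the average number of neighbors is at most $\tau$. Equality holds if and only if every ball has exactly $\tau$ neighbors, all congruent to it.
\end{cor}

\begin{pf}
Only finitely many radii occur, so each ball has finitely many neighbors. The map $(i,j)\mapsto(j,i)$ permutes the orbits of ordered tangent pairs and reverses the sign of $\varphi(\delta_{ij})$. Hence (\ref{total}) holds for the sum over orbits, and the bound follows as before. In the case of equality every $K_i$ vanishes. By Proposition \ref{nonnegative} no ball has a larger neighbor, so tangent balls are congruent. Then $\Delta\log r=0$ and $d_i=\tau$ for all $i$. The converse is clear. \qed
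\end{pf}

\section{Further remarks}

Proposition \ref{local} is useful in other dimensions as well, even if only the first factor of $F$ is allowed to have a moving root. Let $s=2u$, and let $B(s)$ be a positive definite polynomial with mean $\beta>0$ which is nonnegative on $[-2,2]$. Suppose that $c\in(0,1)$ is such that $(s-2+c)B$ is positive definite with mean zero. Then $F=(s-2+z)BY^2$ is admissible, with $F_0=F_1=0$, $F_2=(s-2+c)B$ and $F_3=(1-c)B$. Its weight is
\[
W(x)=\frac{\beta}{B(2)}\Bigl(1-\frac{c}{x^2}\Bigr).
\]
Extend $W$ by zero for $x\le\sqrt c$. The function $W(x)+W(2-x)$ is symmetric about $x=1$, concave on $[\sqrt c,2-\sqrt c]$, and increasing on $[2-\sqrt c,2)$. Its minimum is therefore $W(2-\sqrt c)$. Summing the inequalities $\sum_{j\sim i}W(x_{ij})\le1$ over all balls $i$, we obtain
\begin{equation}\label{simple}
\kappa_n\le\frac{2}{W(2-\sqrt c)} .
\end{equation}
Take $B=(2s^2+4s+1)^2$ for $n=5$ and $B=(s+2)s^2(s+1)^2$ for $n=6,7,9$. These are positive definite because their coefficients in $s$ are nonnegative. With $c$ as in the table below, (\ref{powers}) shows that $(s-2+c)B$ has mean zero and that its other Gegenbauer coefficients, up to its degree, all exceed $4/5$.
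\[
\begin{array}{c|cc|rr}
n&\beta&c&\text{bound (\ref{simple})}&\text{bound of \cite{DKO}}\\ \hline
5&787/35&582/787&59.7&64.022\\
6&16/3&11/16&108.4&121.105\\
7&88/21&92/121&170.8&223.144\\
9&280/99&80/91&460.6&722.629
\end{array}
\]

The concavity of this simpler weight is what keeps it from being sharp. For $n=8$ the second choice of $B$ gives $W(1)=1/240$, but the bound (\ref{simple}) is only about $273$. Moving the double roots in (\ref{F8}) and (\ref{F24}) makes $W$ convex near $x=1$, and this is what allows $\tau W(1+\delta)-1$ to be bounded below by an odd function of $\delta$.

We have not improved the bounds $\kappa_3\le13.606$ and $\kappa_4\le27.439$ of \cite{DKO}. In low dimensions a much wider range of radii carries positive weight, and a more elaborate kernel seems to be required. In particular, the present paper does not determine $\kappa_3$.

\begin{thebibliography}{99}

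\bibitem{CS} J.H. Conway and N.J.A. Sloane, \emph{Sphere Packings, Lattices and Groups}, third ed., Springer, New York, 1999.

\bibitem{CR} D. Cooper and I. Rivin, Combinatorial scalar curvature and rigidity of ball packings, Math. Res. Lett. 3 (1996) 51--60.

\bibitem{DGS} P. Delsarte, J.M. Goethals and J.J. Seidel, Spherical codes and designs, Geom. Dedicata 6 (1977) 363--388.

\bibitem{DKO} M. Dostert, A. Kolpakov and F.M. de Oliveira Filho, Semidefinite programming bounds for the average kissing number, Israel J. Math. 247 (2022) 635--659.

\bibitem{EKZ} D. Eppstein, G. Kuperberg and G.M. Ziegler, Fat 4-polytopes and fatter 3-spheres, in: A. Bezdek (Ed.), \emph{Discrete Geometry}, Dekker, New York, 2003, pp. 239--265.

\bibitem{Gla} A. Glazyrin, Contact graphs of ball packings, J. Combin. Theory Ser. B 145 (2020) 323--340.

\bibitem{Gli} D. Glickenstein, A combinatorial Yamabe flow in three dimensions, Topology 44 (2005) 791--808.

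\bibitem{KS} G. Kuperberg and O. Schramm, Average kissing numbers for non-congruent sphere packings, Math. Res. Lett. 1 (1994) 339--344.

\bibitem{LOV} D. de Laat, F.M. de Oliveira Filho and F. Vallentin, Upper bounds for packings of spheres of several radii, Forum Math. Sigma 2 (2014) e23.

\bibitem{Lev} V.I. Levenshtein, On bounds for packings in $n$-dimensional Euclidean space, Soviet Math. Dokl. 20 (1979) 417--421.

\bibitem{OS} A.M. Odlyzko and N.J.A. Sloane, New bounds on the number of unit spheres that can touch a unit sphere in $n$ dimensions, J. Combin. Theory Ser. A 26 (1979) 210--214.

\bibitem{Sch} I.J. Schoenberg, Positive definite functions on spheres, Duke Math. J. 9 (1942) 96--108.

\end{thebibliography}

\end{document}
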